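# One Fair Bit Suffices: Complete Primitives for Fair Two-Party Computation of Finite Functionalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which ideal primitives allow two parties to compute a functionality with complete fairness, given oblivious transfer. The known complete primitives have inputs that grow with the security parameter. Our main result is that the XOR of two bits is complete for all finite functionalities, including asymmetric, non-Boolean and randomized ones. Any super-logarithmic number of sequential calls gives negligible statistical error, and we prove that this many calls are necessary.

We then characterize all complete primitives among finite deterministic functionalities. A primitive is complete if and only if an explicit bilinear form is nonzero, which can be tested in polynomial time. This yields a zero-one law: every finite Boolean function is either computable with complete fairness or complete.

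Both protocols come from signed solutions of the linear constraints that a fair protocol must satisfy. Scaling such a solution down gives a perfectly simulatable block that makes a little progress, and repeating the block finishes the computation.

## 1 Introduction

> *For he that performeth first, has no assurance the other will performe after.*
>
> — Thomas Hobbes, *Leviathan*

A two-party protocol is *completely fair* if neither party can obtain its output while denying the other party theirs. Cleve (1986) showed that this is unattainable in general: even the XOR of two bits cannot be computed fairly, under any computational assumption. Gordon, Hazay, Katz and Lindell (2011) discovered that some nontrivial functions can be. The subsequent theory has concentrated on *finite* functionalities, whose input and output sets do not depend on the security parameter $\kappa$.

In this paper we ask how the unfair functionalities are related. Suppose that a trusted party evaluates one fixed finite function $g$ and always delivers both outputs. Can the parties then compute every finite functionality fairly? If so, for which $g$? Without fairness, the corresponding questions were answered by Kilian (1988, 1991).

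The simplest candidate is XOR, which amounts to exchanging one bit simultaneously. Even exchanging *two* bits with it is difficult. If the bits are exchanged in turn, a cheating party can choose its second bit after seeing its opponent's first. Authentication does not remove the difficulty. A cheater can work out in advance what it would learn from either result of a call. It can also flip the result received by its opponent, and is caught only after it has learned the correct one.

Our protocol tolerates both attacks. Before each call, each party holds two candidate outputs, a *real* one and a *decoy*, and the call tells it which is which. Table 1 shows how their quality evolves.

| Call | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| Weight of the real candidate | 1/4 | 2/4 | 3/4 | 1 |
| Weight of the decoy | −1/4 | 0 | 1/4 | 2/4 |
| Average | 0 | 1/4 | 2/4 | 3/4 |

*Table 1: A schedule for exchanging two bits. A candidate of weight $m$ has law $m\cdot(\text{truth})+(1-m)\cdot(\text{uniform})$. Until the call is made, the two candidates are on average exactly as good as the previous real one.*

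This schedule alone is not secure. The candidates of the two parties must also be correlated in a particular way, and our formula for the correlation can take negative values. We therefore follow the schedule only rarely, and place the correlation in the remaining rounds, where it is a small perturbation of pure noise.

### 1.1 Our Results

All our reductions may use oblivious transfer (OT). The positive results are statistically secure given ideal OT. The negative results use only efficient adversaries.

**XOR Is Complete.** Every finite functionality can be computed with full security using $\omega(\log\kappa)$ sequential calls to fair XOR (Theorem 7). To our knowledge, no primitive of constant size was previously known to be complete for this class. The number of calls is optimal already for the exchange of two bits (Theorem 3).

**Characterization of Complete Primitives.** With each finite deterministic $g$ we associate two linear spaces and a bilinear form between them. We prove that $g$ is complete exactly when the form is nonzero (Theorem 11). If the form vanishes, every $R$-step protocol for XOR from $g$ has error $\Omega(1/R)$ (Theorem 2).

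**A Zero-One Law.** Every finite Boolean function that cannot be computed fairly is complete (Corollary 12). In particular, all such functions are equivalent, and each of them yields fair coin tossing.

### 1.2 Related Work

**Complete Fairness.** Following Gordon et al. (2011), Asharov (2014) and Makriyannis (2014) enlarged the classes of functions known to be fair and unfair, respectively. Asharov, Beimel, Makriyannis and Omri (2015) characterized the fair Boolean functions with a common output. Daza and Makriyannis (2017) studied general finite functions through *locking strategies*. Our Definition 2 is a linear form of that notion and of the semi-balanced functions of Makriyannis (2014).

From Gordon et al. (2011) we take the use of authenticated backup outputs, and of a secret, geometrically distributed round hidden among fake ones. Related devices underlie partial fairness (Moran, Naor and Segev, 2009; Gordon and Katz, 2010), where the error is inverse polynomial.

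**Complete Primitives.** The closest work is that of Gordon, Ishai, Moran, Ostrovsky and Sahai (2010). They give a primitive of size growing with $\kappa$ that is complete for all efficient functionalities. They also show that no primitive of size $O(\log\kappa)$ has this property, so our theorem cannot extend to all efficient functionalities. Their attack, which guesses the result of a call, is an ingredient of Theorem 3.

Agrawal and Prabhakaran (2013) prove that fair coin tossing is complete for finite functionalities *without inputs*, and that it does not yield XOR. They also extend Cleve's bound to correlated sampling; Theorem 2 is a further extension of Cleve's argument. For completeness without fairness, see Kilian (1991) and Kraschewski and Müller-Quade (2011).

**Two Conflicting Statements.** Two published statements are incompatible with our results if they are read with the standard definition of Section 2.

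- The abstract of Gordon et al. (2010) announces a hierarchy: serial access to a short $\ell$-bit primitive does not give $(\ell+1)$-bit simultaneous broadcast. Theorem 7 gives simultaneous broadcast of any constant length from XOR. Theorem 3 shows that XOR is indeed separated from two-bit exchange if one requires zero error or $O(\log\kappa)$ calls.
- Asharov, Lindell and Rabin (2013) state that only *balanced* Boolean functions imply fair coin tossing information-theoretically, even given OT. Section 5.2 exhibits an unbalanced function that is complete.

We have not determined whether these discrepancies arise from the definitions or from the arguments in those papers. Neither statement is used below.

## 2 Preliminaries

A deterministic finite functionality is a map $f=(f_1,f_2):X\times Y\to A\times B$ between fixed finite sets. Party $P_1$ holds $x$ and should receive $f_1(x,y)$. Party $P_2$ holds $y$ and should receive $f_2(x,y)$.

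We also allow randomized functionalities with rational probabilities. Such a functionality is a deterministic function of $x$, $y$ and a uniform $r\in\mathbb Z_M$. It is realized perfectly by one call to the deterministic functionality in which each party also supplies a uniform $r_i$, with $r=r_1+r_2$. Hence it suffices to compute deterministic $f$.

We write $\delta_a$ for the point mass at $a$, and $\otimes$ for the product of signed measures.

### 2.1 Full Security and Completeness

In the *ideal model*, a trusted party collects both inputs, replaces a missing input by a default, and delivers both outputs. A protocol has *error* $\epsilon$ if the following hold for all inputs:

- Two honest parties obtain the prescribed outputs, up to error $\epsilon$.
- Every adversary controlling one party has an ideal-model simulator such that the joint law of the adversary's view and the honest output differs by at most $\epsilon$ between the two models.

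The difference is statistical distance in the positive results and distinguishing advantage in the negative ones. Adversaries are static, malicious, rushing and non-uniform. Negligible error is called *full security*, and it includes complete fairness.

In the *$g$-hybrid model*, the parties can send messages, call ideal OT, and call a trusted party for $g$ in either orientation. They do so one step at a time, in a fixed order. Missing messages and inputs are replaced by defaults.

**Definition 1 (Completeness).** A functionality $g$ is *complete* if every finite functionality has a polynomial-time, fully secure protocol in the $g$-hybrid model.

By sequential composition (Canetti, 2000), these reductions are transitive, and ideal OT can be replaced by a secure OT protocol. Our simulators are efficient and never rewind. We ignore the negligible error of sampling rational probabilities with fair coins.

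### 2.2 Dealer Protocols

In a *dealer protocol*, a dealer receives $x$ and $y$ and draws, once and for all, a list of messages for each party. In the $i$-th *release*, each party receives its $i$-th message. A corrupted party sees its message first and may then *withhold* the other party's message. In that case the honest party halts and outputs its current *backup*. Calls to $g$ may take place between releases, and the dealer does not observe them.

The dealer can be removed by the standard method of Gordon et al. (2011).

**Lemma 1.** *An efficient dealer protocol with error $\epsilon$ yields a $g$-hybrid protocol with the same number of calls to $g$ and error $\epsilon+\mathrm{negl}(\kappa)$.*

Omitted proofs appear in Appendix A.

## 3 Obstructions to Fair Reductions

We first identify primitives that cannot be complete.

**Definition 2 (Correlating primitive).** Let $g:U\times V\to C\times D$ be deterministic. Vectors $k\in\mathbb R^{U\times C}$ and $\ell\in\mathbb R^{V\times D}$ are *locking* if
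$$\sum_u k(u,g_1(u,v))=0\ \text{ for all }v,\qquad \sum_v \ell(v,g_2(u,v))=0\ \text{ for all }u. \tag{1}$$
The primitive $g$ is *correlating* if, for some locking $k$ and $\ell$,
$$\langle k,\ell\rangle_g:=\sum_{u,v}k(u,g_1(u,v))\,\ell(v,g_2(u,v))\ne0 .$$

A locking vector is a score that a party with uniform input computes from its input and output, and whose mean the opponent cannot move. A primitive is correlating if two such scores can be correlated. This is decided by computing bases of the two spaces in (1) and evaluating the form on them.

Below, a *step* is a one-bit message, a bit OT, or a call to the primitive.

**Theorem 2.** *If $g$ is not correlating, then every $g$-hybrid protocol for XOR with $R$ steps has error $\Omega(1/R)$.*

Even with XOR available, reductions cannot in general be exact.

**Theorem 3.** *Every XOR-hybrid protocol for exchanging two-bit strings that has $R$ steps, of which $r$ are calls to XOR, has error $\Omega(2^{-r}/R)$. Hence full security requires $r=\omega(\log\kappa)$.*

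The reason is that one call can at best halve the probability that a backup is wrong. We therefore aim for protocols in which this probability decays geometrically.

## 4 Computing Every Finite Functionality from XOR

Fix a deterministic $f$ and let $N=\max\{|X|,|Y|\}$. For inputs $(x,y)$, define the laws of a *true* and a *fake* output of $P_1$, and their difference:
$$T_1=\delta_{f_1(x,y)},\qquad F_1=\frac1{|Y|}\sum_{y'}\delta_{f_1(x,y')},\qquad \Delta_1=T_1-F_1 .$$
Define $T_2,F_2,\Delta_2$ symmetrically. Each party can sample a fake output on its own.

### 4.1 Blocks of Candidates

The protocol consists of $n$ independent blocks. A block has the *slots*
$$I=\{0^+\}\cup\{t^+,t^-:1\le t\le N\},$$
where $t^+$ holds the real candidate at time $t$ and $t^-$ holds the decoy. Their weights are
$$m_{t^+}=t/N,\qquad m_{t^-}=(t-2)/N .$$

For each block, the dealer draws a flag in $\{0,1\}$ and lists $\alpha\in A^I$ and $\beta\in B^I$, as specified in Section 4.2. It also draws independent uniform bits $u_t,v_t$ and sets $s_t=u_t\oplus v_t$. The $t$-th *table* of $P_1$ has $\alpha_{t^+}$ in position $s_t$ and $\alpha_{t^-}$ in position $1-s_t$. The tables of $P_2$ are formed from $\beta$ in the same way.

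> **Protocol 1.** Repeat the following block $n$ times.
>
> 1. Each party sets its backup to a fresh fake output.
> 2. Release $\alpha_{0^+}$ to $P_1$ and $\beta_{0^+}$ to $P_2$. These become the backups.
> 3. For $t=1,\dots,N$:
>    - (a) Release to each party its $t$-th table, together with $u_t$ for $P_1$ and $v_t$ for $P_2$.
>    - (b) Call XOR on $(u_t,v_t)$. Each party's backup becomes the table entry indexed by the result.
>    - (c) Release $s_t$ to both. A party whose result differs from $s_t$ halts and outputs its backup.
> 4. Release the flag to both. If it is 1, both halt and output their backups.
>
> If all $n$ flags are 0, each party outputs a fresh fake output.

A party that detects cheating in Step 3(c) outputs the *decoy*, although it now knows which entry is real. Thus a cheater that has flipped a call has no further influence on the honest output.

### 4.2 Correlating the Candidates

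For $p=1,2$, let
$$\bar F_p=F_p^{\otimes I},\qquad Q_p=\bigotimes_{i\in I}(F_p+m_i\Delta_p).$$
Each $Q_p$ is a probability measure, because $-1/N\le m_i\le1$ and $F_p$ gives the true output mass at least $1/N$. It depends only on the input and the true output of $P_p$.

A flagged block will have law $Q_1\otimes Q_2$. An unflagged block will have law $\bar F_1\otimes\bar F_2$ plus a small correction with zero marginals, which neither party can see on its own.

**Tilts.** Some perturbations are harmless. Fix $x$, and consider a signed measure $R(h,b)$ that depends on $y$, where $h$ ranges over a finite set and $b\in B$. We call $R$ a *tilt* if
$$R(h,\cdot)=\sum_{x'}\chi(h;x')\,\delta_{f_2(x',y)},\qquad \sum_{x'}\chi(h;x')=0, \tag{2}$$
with $\chi$ independent of $y$. A simulator for $P_1$ can produce a small tilt by adjusting the law of the input $x'$ that it submits.

For example, $\bar F_1\otimes\Delta_2$ is a tilt. Tilts are preserved by linear combinations, and by randomized maps of $h$, provided that these do not depend on $y$.

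The next lemma handles flipped calls. It splits $\Delta_1\otimes\Delta_2$ into a part that one party's simulator can produce and a part that is a tilt for the other party.

**Lemma 4.** *There are rational signed measures $H_1,H_2$ on $A\times B$, depending on $(x,y)$, that have zero marginals, are supported within the support of $F_1\otimes F_2$, and satisfy the following.*

1. *For each $x$ there is a function $\psi$, independent of $y$, such that*
$$(H_1-\Delta_1\otimes\Delta_2)(a,\cdot)=\sum_{x'}\psi\big(a;x',f_1(x',y)\big)\,\delta_{f_2(x',y)} .$$
2. *$H_2$ is a tilt.*

*Both statements also hold with the roles of the parties exchanged.*

**The Correction.** Define a symmetric matrix $(c_{ij})_{i,j\in I}$ as follows. If $i$ and $j$ belong to different times, $c_{ij}$ is the weight of the earlier slot. Within one time,
$$c_{t^+t^+}=c_{t^-t^-}=m_{t^+},\qquad c_{t^+t^-}=c_{t^-t^+}=m_{t^-}.$$

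A bracketed superscript places a signed measure in the indicated slots and fills all other slots with independent fake outputs. Thus $\Delta_1^{[i]}$ is a measure on $A^I$, and $H_1^{[i,j]}$ is a measure on $A^I\times B^I$ with $H_1$ on the pair $(\alpha_i,\beta_j)$. Let
$$\begin{aligned}
Z={}&\sum_j(1-m_j)\,(Q_1-\bar F_1)\otimes\Delta_2^{[j]}+\sum_i(1-m_i)\,\Delta_1^{[i]}\otimes(Q_2-\bar F_2)\\
&+\sum_{i,j}(c_{ij}-m_i-m_j+m_im_j)\,(\Delta_1\otimes\Delta_2)^{[i,j]}\\
&+\frac2N\sum_{t=1}^N\Big(H_1^{[t^+,t^-]}-H_1^{[t^-,t^-]}+H_2^{[t^-,t^+]}-H_2^{[t^-,t^-]}\Big).
\end{aligned} \tag{3}$$
This expression is symmetric in the parties. Its marginals on $\alpha$ and on $\beta$ vanish, and its support lies within that of $\bar F_1\otimes\bar F_2$.

Let $\eta>0$ be a small rational constant and let $\theta=\eta/(1-\eta)$. The dealer proceeds as follows.

- With probability $\eta$, the flag is 1 and $(\alpha,\beta)\sim Q_1\otimes Q_2$.
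- Otherwise, the flag is 0 and $(\alpha,\beta)\sim\bar F_1\otimes\bar F_2+\theta Z$.

The second law is a probability measure for all $(x,y)$ once $\eta$ is small enough. Overall, $(\alpha,\beta)$ has law
$$(1-\eta)\,\bar F_1\otimes\bar F_2+\eta\,(Q_1\otimes Q_2+Z). \tag{4}$$

### 4.3 Security of the Protocol

An honest $P_2$ outputs at most one of its candidates, so we only need the joint law of $\alpha$ and a single $\beta_j$. For a signed measure $\mu$ on $A\times B$, let $\mu^{[i]}$ be the measure on $A^I\times B$ with $\mu$ on $(\alpha_i,b)$ and independent fake outputs in the other slots.

**Lemma 5.** *Up to a tilt, the marginal of $Q_1\otimes Q_2+Z$ on $(\alpha,\beta_j)$ equals*
$$Q_1\otimes T_2+\sum_i(c_{ij}-m_i)(\Delta_1\otimes\Delta_2)^{[i]}+
\begin{cases}0&\text{if } j=t^+,\\ \frac2N\big(H_1^{[t^+]}-H_1^{[t^-]}\big)&\text{if } j=t^-.\end{cases}$$

The first term is what a simulator obtains by submitting $x$. The matrix $c$ is chosen so that, whenever the adversary makes a decision, the remaining terms vanish or are antisymmetric in two table entries whose order it does not yet know. They therefore cancel in its view.

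**Lemma 6.** *For sufficiently small $\eta$, depending only on $f$, every adversary in Protocol 1 can be simulated perfectly.*

Since $m_{N^+}=1$, two honest parties obtain the correct outputs unless all flags are 0. Together with Lemmas 1 and 6, this proves our main theorem.

**Theorem 7.** *XOR is complete. More precisely, for every finite functionality $f$ there are constants $N$ and $\eta>0$ such that, for every polynomially bounded $n$, there is an XOR-hybrid protocol for $f$ with at most $nN$ calls to XOR and statistical error $(1-\eta)^n+\mathrm{negl}(\kappa)$.*

## 5 Beyond XOR: All Complete Deterministic Primitives

We now compute XOR from an arbitrary correlating $g:U\times V\to C\times D$. Write bits as signs, so that the desired output is $z=xy$.

There are two new difficulties. A wrong input to $g$ may go undetected, and the scores given by locking vectors may be only weakly correlated. We overcome them by revealing $z$ through a public random walk with small steps.

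### 5.1 A Random Walk Towards the Output

Let $(u,v)$ be uniform on $U\times V$, and put $k^\star=k(u,g_1(u,v))$ and $\ell^\star=\ell(v,g_2(u,v))$. Since (1) is a rational system, we can choose rational locking vectors with $\mathbb E[k^\star\ell^\star]=1$. Let $\rho=1-k^\star\ell^\star$, so that $\mathbb E[\rho]=0$. Introduce a new symbol $\circ$, and set $k(u,\circ)=\ell(v,\circ)=0$.

A block consists of a uniform triple $(W,u,v)\in\{\pm1\}\times U\times V$ and of signs $(\sigma_c)_{c\in C\cup\{\circ\}}$ and $(\tau_d)_{d\in D\cup\{\circ\}}$. Given the triple, the signs have the following density relative to the uniform distribution:
$$\begin{aligned}\Psi=1&+\frac W\lambda\sum_c\sigma_c\big(\rho+k(u,c)\ell^\star\big)+\frac W\lambda\sum_d\tau_d\big(\rho+k^\star\ell(v,d)\big)\\&+\frac1{\lambda^2}\sum_{c,d}\sigma_c\tau_d\big(\rho+k(u,c)\ell(v,d)\big).\end{aligned} \tag{5}$$
Here $\lambda\ge2$ is an integer constant large enough that $\Psi>0$.

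Take $n$ independent blocks, with signs $W_1,\dots,W_n$, and define the martingale
$$S_0=0,\qquad S_j=S_{j-1}+(1-|S_{j-1}|)\,W_j/\lambda\ \in[-1,1].$$
Finally, draw a sign $z$ with mean $S_n$. Denote the resulting law by $\mathbb P$.

Negating all signs preserves $\mathbb P$, so $z$ is uniform. The dealer samples from $\mathbb P$ conditioned on $z=xy$. It does so by sampling from $\mathbb P$ and negating all signs if $z\ne xy$.

> **Protocol 2.** In block $j=1,\dots,n$, each party keeps a value $\vartheta$, initially 0. Its backup is a fresh random sign with mean $S_{j-1}+(1-|S_{j-1}|)\vartheta$.
>
> 1. Release $\sigma_\circ$ to $P_1$ and $\tau_\circ$ to $P_2$. Each party sets $\vartheta$ to the sign received.
> 2. Release $(u,(\sigma_c)_{c\in C})$ to $P_1$ and $(v,(\tau_d)_{d\in D})$ to $P_2$.
> 3. Call $g$ on $(u,v)$. On result $c$, $P_1$ sets $\vartheta=\sigma_c$. On result $d$, $P_2$ sets $\vartheta=\tau_d$.
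> 4. Release $(u,v)$ to both. A party whose result disagrees with $g(u,v)$ halts and outputs its backup.
> 5. Release $W_j$ to both.
>
> After block $n$, each party outputs a random sign with mean $S_n$.

### 5.2 Characterization of Complete Primitives

The density (5) is designed so that an adversary cannot bias the honest output by making the honest party halt. A *move* of the adversary is either a decision whether to withhold or a choice of input to $g$. If that input changes the honest party's result, we regard the honest party as halting at this move, since its output no longer depends on the adversary.

**Lemma 8.** *Fix a view at which the adversary moves, and fix the move. Let $E$ be the event that this view occurs and the honest party halts at this move, and let $b$ be its output. Then $\mathbb E[\mathbf 1_E(b-z)]=0$ under $\mathbb P$.*

Equivalently, the probability of halting with the wrong output does not depend on $z$. A simulator can then decide whether to submit $x$ or $-x$ before it knows $z$.

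**Lemma 9.** *Every adversary in Protocol 2 can be simulated perfectly.*

**Lemma 10.** *Two honest parties in Protocol 2 both output $xy$ with probability $1-2^{-\Omega(n)}$.*

Thus every correlating $g$ yields XOR, and hence every finite functionality by Theorem 7. Theorem 2 gives the converse.

**Theorem 11.** *A finite deterministic functionality is complete if and only if it is correlating.*

**Corollary 12.** *Assume that OT exists, and let $g:U\times V\to\{0,1\}$ give the same output to both parties. Then exactly one of the following holds: $g$ is computable with full security in the plain model, or $g$ is complete.*

For example, consider the Boolean function with matrix
$$M=\begin{pmatrix}1&0&0&0\\0&1&0&0\\0&0&1&0\\1&1&0&1\end{pmatrix}.$$
For $p=(0,0,1,1)$ and $q=(1,1,1,-1)$, the vectors $k(u,c)=p_uc-\frac14$ and $\ell(v,d)=q_vd-\frac14$ are locking, and $\langle k,\ell\rangle_g=1$. So the function is complete. Since $M$ is invertible and $Mq=\mathbf 1$, no probability distribution on the columns gives all rows the same mean. The function is therefore not balanced in the sense of Asharov et al. (2013).

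## 6 Conclusion and Discussions

We showed that a fair exchange of one bit suffices for the fair computation of every finite two-party functionality, with an optimal number of calls as a function of $\kappa$. We also determined all finite deterministic primitives that are complete.

Three questions remain. First, randomized primitives are not classified. The zero-one law fails for them, since coin tossing is unfair but does not yield XOR (Agrawal and Prabhakaran, 2013). Second, our constant $1/\eta$ can be very large in terms of $|X|$ and $|Y|$, and we do not know whether XOR suffices for domains of polynomial size. Third, we do not know whether an analogue of Theorem 7 holds for more than two parties without an honest majority.

## A Omitted Proofs

### A.1 Proofs in Section 2

**Proof of Lemma 1.** Given ideal OT, every efficient randomized functionality can be computed with statistical security *with abort*, where the adversary may block the honest output after seeing its own (Kilian, 1988; Ishai, Prabhakaran and Sahai, 2008).

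Apply this to the functionality that runs the dealer and splits each message, encoded with a fixed length, as $M=M'\oplus M''$ with $M'$ uniform. The recipient gets $M'$ and a fresh one-time authentication key with forgery probability $2^{-\kappa}$. The other party gets $M''$ and its tag. If this computation aborts, the honest party outputs its initial backup. A release is carried out by sending the shares $M''$ with their tags. A missing or invalid share counts as withholding.

An adversary for this protocol is emulated in the dealer protocol as follows. Forward its input to the dealer, and give it uniform shares together with honestly generated keys and tags. If it aborts, withhold the first release. When the dealer supplies a message $M$, send the adversary $M\oplus M'$ with a valid tag. Withhold unless it returns the share and tag that it was given. The emulation is exact unless a tag is forged. ∎

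### A.2 Proofs in Section 3

In both proofs the inputs are uniform, and $\epsilon$ bounds the error against the polynomially many efficient attacks that we use. Let $a_t$ be the output of $P_1$ when $P_2$ is honest for $t$ steps and uses defaults afterwards. It is efficiently computable from the view of $P_1$ after step $t$, which includes its random tape. Define $b_t$ symmetrically. Expectations refer to an honest execution.

**Proof of Theorem 2.** Write outputs as signs. The ideal honest output is uniform, so under every efficient attack the real one has mean at most $2\epsilon$ in absolute value. Since $a_0$ and $b_0$ are independent, $\mathbb E[a_0b_0]=O(\epsilon)$. By correctness, $\mathbb E[a_Rb_R]\ge1-2\epsilon$. It suffices to show that each step changes $\mathbb E[a_tb_t]$ by $O(\epsilon)$.

A functionality that gives one party a constant output is not correlating. Indeed, if $k$ is evaluated only at one value of $c$, then the sum over $v$ in $\langle k,\ell\rangle$ vanishes by (1). Hence every step, including a message or an OT, is a call to a non-correlating functionality $h$ from a fixed finite list.

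Before step $t$, the view of $P_1$ determines its input $u$. It also determines the value $a(c)$ that $a_t$ would take on each result $c$. Define $v$ and $b(d)$ similarly.

Let $E$ be an efficiently decidable event in this view, and let $u'$ be any input. Consider the attack that is honest before step $t$, submits $u'$ on $E$ and the default otherwise, and uses defaults afterwards. The honest output is $b(h_2(u',v))$ on $E$ and $b_{t-1}$ otherwise. Comparing with the same attack for $E=\varnothing$ gives
$$\mathbb E\big[\phi\cdot\big(b(h_2(u',v))-b_{t-1}\big)\big]=O(\epsilon) \tag{6}$$
for $\phi=\mathbf 1_E$. By linearity, (6) holds for every efficient function $\phi$ of the view with values in $\{0,\pm1,\pm2\}$.

Take $\phi=a_{t-1}\mathbf 1_{u=u'}$ and sum over $u'$. This gives $\mathbb E[a_{t-1}(b_t-b_{t-1})]=O(\epsilon)$. Symmetrically, $\mathbb E[(a_t-a_{t-1})b_{t-1}]=O(\epsilon)$.

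For the remaining term, define the matrix
$$\Gamma(u',c;v',d)=\mathbb E\big[\mathbf 1_{u=u'}(a(c)-a_{t-1})\cdot\mathbf 1_{v=v'}(b(d)-b_{t-1})\big].$$
By (6), every row of $\Gamma$ satisfies the locking equations of $P_2$ up to $O(\epsilon)$. It is therefore within $O(\epsilon)$ of a locking vector. The same holds for the columns and $P_1$. If $\Pi_1,\Pi_2$ are the orthogonal projections onto the two locking spaces, then
$$\Gamma-\Pi_1\Gamma\Pi_2=(\Gamma-\Pi_1\Gamma)+\Pi_1(\Gamma-\Gamma\Pi_2)=O(\epsilon).$$
The matrix $\Pi_1\Gamma\Pi_2$ is a sum of products $k\ell^{\top}$ of locking vectors, and each has $\langle k,\ell\rangle_h=0$. Consequently,
$$\mathbb E[(a_t-a_{t-1})(b_t-b_{t-1})]=\sum_{u',v'}\Gamma\big(u',h_1(u',v');v',h_2(u',v')\big)=O(\epsilon).$$
Adding the three estimates completes the proof. ∎

**Proof of Theorem 3.** Here $P_1$ should output $y$ and $P_2$ should output $x$. Let $p_t=\Pr[a_t\ne y]$ and $q_t=\Pr[b_t\ne x]$. Then $p_0=3/4$ and $p_R\le\epsilon$.

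Let $E$ be an efficiently decidable event in the view of $P_1$ after step $t$. Consider the attack that switches to defaults on $E$ and stays honest otherwise. On inputs $(x,y)$, the honest output differs from $x$ with probability within $\epsilon$ of $\Pr[E,\ b_t\ne x\mid x,y]$. In the ideal model, the law of the honest output does not depend on $y$. Hence $\Pr[E,\ b_t\ne x\mid x,y]$ varies by at most $3\epsilon$ as $y$ varies.

Now let $L\subseteq\{0,1\}^2$ be a set of fixed size that is computed from this view. Summing over the possible values of $L$ gives
$$\Pr[y\notin L,\ b_t\ne x]=(1-|L|/4)\,q_t\pm O(\epsilon). \tag{7}$$
With $L=\{a_t\}$, we obtain $\Pr[a_t\ne y,\ b_t\ne x]=\frac34q_t\pm O(\epsilon)$. By symmetry, this probability is also $\frac34p_t\pm O(\epsilon)$. So $|p_t-q_t|=O(\epsilon)$ for all $t$.

If step $t+1$ is a message or an OT, one party receives nothing and its backup is unchanged. Therefore $p_{t+1}\ge p_t-O(\epsilon)$.

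If step $t+1$ is a call to XOR, let $L$ be a set of size two containing both possible values of $a_{t+1}$. Then (7) gives $p_{t+1}\ge p_t/2-O(\epsilon)$.

It follows that $\epsilon\ge p_R\ge\frac34\,2^{-r}-O(R\epsilon)$. ∎

### A.3 Proofs in Section 4

**Proof of Lemma 4.** Let $e_{x',a'}$ be the unit vectors of $\mathbb Q^{X\times A}$. Put $w_y=\sum_{x'}e_{x',f_1(x',y)}$, let $\bar w$ be the average of the $w_y$, and let $\mathcal E$ be the span of the vectors $w_y-\bar w$.

Vectors in $\mathcal E$ have coordinate sum 0, whereas $\bar w$ has coordinate sum $|X|$. Hence there is a rational linear map $\Pi:\mathbb Q^{X\times A}\to\mathcal E$ that is the identity on $\mathcal E$ and sends $\bar w$ to 0. Write
$$\Pi e_{x',a'}=\sum_{y'}\xi(x',a';y')\,w_{y'},\qquad\sum_{y'}\xi(x',a';y')=0 .$$
Row $x$ of this vector is the signed measure
$$\pi_{x',a'}=\sum_{y'}\xi(x',a';y')\,\delta_{f_1(x,y')}$$
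on $A$. It has total mass zero and does not depend on $y$. Row $x$ of the identity $\Pi w_y=w_y-\bar w$ reads
$$\sum_{x'}\pi_{x',f_1(x',y)}=\Delta_1. \tag{8}$$

Define
$$H_1=\sum_{x'}\pi_{x',f_1(x',y)}\otimes\big(\delta_{f_2(x',y)}-F_2\big),$$
and define $H_2$ by exchanging the parties. The claims on marginals and supports hold term by term.

By (8),
$$H_1-\Delta_1\otimes\Delta_2=\sum_{x'}\pi_{x',f_1(x',y)}\otimes\delta_{f_2(x',y)}-\Delta_1\otimes T_2 .$$
This is statement 1, with
$$\psi(a;x',a')=\pi_{x',a'}(a)-\mathbf 1_{x'=x}\big(\mathbf 1_{a=a'}-F_1(a)\big).$$

Moreover, $H_1(\cdot,b)=\sum_{y'}\chi(b;y')\,\delta_{f_1(x,y')}$, where
$$\chi(b;y')=\sum_{x'}\xi\big(x',f_1(x',y);y'\big)\big(\mathbf 1_{f_2(x',y)=b}-F_2(b)\big).$$
These coefficients do not depend on $x$, and they sum to zero over $y'$. This is statement 2 with the parties exchanged. The other two claims follow by symmetry. ∎

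**Proof of Lemma 5.** The marginal of $Q_1\otimes Q_2$ on $(\alpha,\beta_j)$ is
$$Q_1\otimes T_2-(1-m_j)\,Q_1\otimes\Delta_2 .$$
In the first sum of (3), only the term with index $j$ survives, because $\Delta_2$ has total mass zero. Adding it gives
$$Q_1\otimes T_2-(1-m_j)\,\bar F_1\otimes\Delta_2,$$
whose last term is a tilt.

The marginal of $Q_2-\bar F_2$ on slot $j$ is $m_j\Delta_2$. So the second and third sums together contribute $(\Delta_1\otimes\Delta_2)^{[i]}$ with coefficient
$$(1-m_i)m_j+c_{ij}-m_i-m_j+m_im_j=c_{ij}-m_i .$$

In the fourth sum, only terms whose second index is $j$ survive. Those involving $H_2$ are tilts by Lemma 4. Those involving $H_1$ are the ones in the statement. ∎

**Proof of Lemma 6.** By symmetry, let $P_1$ be corrupted. Fix its random tape, and let $x$ be the input that it gives the dealer. The adversary *exits* when it withholds a release or flips its input to XOR.

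A *partial view* $h$ is an initial segment of the dealer's messages to $P_1$ within one block, excluding the flag. The result of call $t$ is determined by $u_t$, $s_t$ and the adversary's input, so it need not be recorded. Let $F(h)$ and $Q(h)$ be the probabilities of $h$ when $\alpha\sim\bar F_1$ and $\alpha\sim Q_1$, respectively. Only views with $F(h)>0$ occur.

*Withholding.* Suppose that the adversary withholds after seeing $h$, and let $b$ be the honest backup. We claim that
$$\Pr[h,b]=\eta\,Q(h)T_2(b)+(1-\eta)F(h)F_2(b)+\eta\,R(h,b) \tag{9}$$
for a tilt $R$. We use (4) and Lemma 5. Terms $(\Delta_1\otimes\Delta_2)^{[i]}$ for slots $i$ that have not been released vanish when $\alpha_i$ is summed out.

- *Step 2.* The backup is an independent fake output, and $Q(h)=F(h)$ because $m_{0^+}=0$. So (9) holds with $R=-F\otimes\Delta_2$.

- *Step 3(c) at time $t$.* Here $j=t^+$, and $c_{ij}=m_i$ for every slot $i$ of time at most $t$. So (9) holds.

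- *Step 3(a) at time $t$.* Here $j=(t-1)^+$. Among the released slots, only $t^+$ and $t^-$ have $c_{ij}\ne m_i$. They contribute
$$\tfrac1N\big((\Delta_1\otimes\Delta_2)^{[t^-]}-(\Delta_1\otimes\Delta_2)^{[t^+]}\big).$$
This changes sign when $\alpha_{t^+}$ and $\alpha_{t^-}$ are swapped. The unseen bit $s_t$ is uniform and independent of $\alpha$, $\beta$, $u_t$ and all earlier bits. Summing over it cancels the contribution, so (9) holds.

- *Step 4.* Equation (9) holds as in Step 3(c) at time $N$. The adversary also sees the flag. Since $m_{N^+}=1$, flag 1 accounts for exactly the first term of (9), and flag 0 for the other two.

*Flipping.* Suppose that the adversary flips call $t$ after seeing $h$. It then learns $s=s_t$, and the honest output is $b=\beta_{t^-}$.

For $j=t^-$, the coefficient $c_{ij}-m_i$ is zero for earlier times, $-2/N$ for $i=t^+$, and $2/N$ for $i=t^-$. Apart from $Q_1\otimes T_2$ and a tilt, Lemma 5 therefore leaves
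$$\tfrac2N\big(G^{[t^+]}-G^{[t^-]}\big),\qquad G=H_1-\Delta_1\otimes\Delta_2 .$$
Expand $G$ by Lemma 4. For each $(x',a')$, the resulting coefficient depends on the two slots of time $t$ through
$$\psi(\alpha_{t^+};x',a')F_1(\alpha_{t^-})-\psi(\alpha_{t^-};x',a')F_1(\alpha_{t^+}).$$
For a fixed table, this takes opposite values for $s=0$ and $s=1$. Adding the tilt back, we obtain
$$\begin{aligned}\Pr[h,s,b]={}&\eta\,Q(h,s)T_2(b)+\tfrac{1-\eta}{2}F(h)F_2(b)\\&+\eta\sum_{x'}\zeta\big(h,s;x',f_1(x',y)\big)\,\mathbf 1_{b=f_2(x',y)},\end{aligned} \tag{10}$$
where $\zeta$ does not depend on $y$ and satisfies
$$\zeta(h,0;x',a')+\zeta(h,1;x',a')=\chi(h;x'),\qquad\sum_{x'}\chi(h;x')=0 \tag{11}$$
for some $\chi$ that does not depend on $a'$.

*The simulator.* At the start of each block, the simulator draws a flag that equals 1 with probability $\eta$.

If the flag is 1, it submits $x$, learns $f_1(x,y)$, and runs the block with $\alpha\sim Q_1$. The execution ends in this block.

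If the flag is 0, it generates the messages one at a time according to $F$, which requires no knowledge of $y$. If the adversary exits after seeing $h$, the simulator submits $x'$ with probability
$$p(x')=\frac1{|X|}+\theta\,\frac{\chi(h;x')}{F(h)} .$$
For withholding, $\chi$ is given by (2) for the tilt in (9). For flipping, it is given by (11). In the latter case, the simulator receives $a'=f_1(x',y)$ and then chooses $s$ with probability
$$\frac1{p(x')}\left(\frac1{2|X|}+\theta\,\frac{\zeta(h,s;x',a')}{F(h)}\right).$$
It answers the call and the next release accordingly. If all $n$ blocks pass with flag 0, it submits a uniform input.

By (2) and (11), each of these distributions sums to one. There are finitely many coefficients, and they depend only on $f$. So all the probabilities are positive when $\eta$ is small enough.

*Comparison.* Within a block, the simulator's flag-1 branch produces the first term of (9) or (10), and its flag-0 branch produces the other two.

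A block completed with flag 1 and view $h$ has probability $\eta Q(h)$ in both models, and the honest output is then $f_2(x,y)$. A block completed with flag 0 and view $h$ has probability $(1-\eta)F(h)$ in both models, because $Z$ has zero marginals.

Finally, the blocks are independent given $(x,y)$, and the honest party carries nothing but its input from one block to the next. The probability of a full view together with an honest output is thus a product over blocks, and the factors agree in the two models. ∎

### A.4 Proofs in Section 5

Protocol 2 is symmetric, so let $P_1$ be corrupted. After it chooses an input to $g$, we include $(u,v)$ in its view at once. This pair determines its result, and it is the next message that it receives anyway.

**Proof of Lemma 8.** Suppose that the move lies in block $j$. Given the first $j$ blocks and the honest party's coins, $z$ has mean $S_j$. This proves the claim when the honest party halts normally after block $n$.

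In the other cases, write $E=E_0\cap E'$. Here $E_0$ concerns the earlier blocks and fixes $S_{j-1}$, while $E'$ concerns the variables $(W,u,v,\sigma)$ of block $j$. Let $\vartheta$ be the honest party's value. By independence of the blocks,
$$\mathbb E[\mathbf 1_E(b-z)]=\mathbb P(E_0)\,\frac{1-|S_{j-1}|}{\lambda}\,\mathbb E[\mathbf 1_{E'}(\lambda\vartheta-W)].$$
We show that the last expectation vanishes.

Fix $(W,u,v,\sigma)$ and $d\in D\cup\{\circ\}$. By (5), the averages of $\lambda\tau_d\Psi$ and of $W\Psi$ over uniform $\tau$ are, respectively,
$$W\big(\rho+k^\star\ell(v,d)\big)+\frac1\lambda\sum_c\sigma_c\big(\rho+k(u,c)\ell(v,d)\big)$$
and
$$W+\frac1\lambda\sum_c\sigma_c\big(\rho+k(u,c)\ell^\star\big).$$
Since $\rho-1=-k^\star\ell^\star$, the average of $(\lambda\tau_d-W)\Psi$ equals
$$\big(\ell(v,d)-\ell^\star\big)\Big(Wk^\star+\frac1\lambda\sum_c\sigma_c\,k(u,c)\Big). \tag{12}$$

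There are four cases.

- *Withholding in Step 1.* Here $\vartheta=0$, and $E'$ fixes only $\sigma_\circ$. We have $\mathbb E[\mathbf 1_{E'}W]=\sigma_\circ\mathbb E[\rho]/(2\lambda)=0$.

- *Withholding in Step 2.* Here $\vartheta=\tau_\circ$, and $E'$ fixes $(u,\sigma)$. Sum (12), with $d=\circ$, over $W$ and $v$. The sum over $W$ removes the term $Wk^\star$. What remains is a multiple of $\sum_v\ell^\star$, which is zero by (1).

- *Submitting $u'$ in Step 3.* Here $\vartheta=\tau_d$ with $d=g_2(u',v)$. The event $E'$ fixes $(u,\sigma)$ and requires $d\ne g_2(u,v)$. Expression (12) is zero for the excluded values of $v$, so we may sum over all $W$ and $v$. We obtain a multiple of $\sum_v\ell(v,g_2(u',v))-\sum_v\ell(v,g_2(u,v))$, which is zero by (1).

- *Withholding in Step 4 or 5.* The honest party has not halted earlier, so $\vartheta=\tau_d$ with $d=g_2(u,v)$. Then (12) vanishes identically. ∎

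**Proof of Lemma 9.** Fix the adversary's random tape, and let $x$ be its input to the dealer. Write $\mathbb P_z$ for $\mathbb P$ conditioned on $z$. The real execution follows $\mathbb P_{xy}$.

The adversary's views form a tree rooted at the empty view. The move at a node $h$ leads either to a *live* child, at which the adversary moves again, or to a *terminal* child, at which the honest party halts.

Since $z$ is uniform, for any event $E$,
$$\mathbb P_{+1}[E,\ b\ne z]-\mathbb P_{-1}[E,\ b\ne z]=\mathbb E[\mathbf 1_E\,z(1-bz)]=\mathbb E[\mathbf 1_E(z-b)].$$
By Lemma 8, the quantity
$$\mu(h)=\sum_{\text{terminal children }h'}\mathbb P_z[h',\ b\ne z]$$
is therefore independent of $z$.

We now use a maximal coupling of the two laws of the view. Let $\nu(h)=\min_z\mathbb P_z[h]$. Then
$$\mu(h)+\sum_{\text{live children }h'}\nu(h')\le\nu(h),$$
because the left side is at most $\mathbb P_z[h]$ for both values of $z$.

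If the simulator has not yet submitted an input, it acts at $h$ as follows.

- With probability $\nu(h')/\nu(h)$, it moves to the live child $h'$ without submitting.
- With probability $\mu(h)/\nu(h)$, it submits $-x$ and thereby learns $z$. It then picks a terminal child $h'$ with probability $\mathbb P_z[h',\ b\ne z]/\mu(h)$.
- Otherwise, it submits $x$ and thereby learns $z$.

Once it has submitted $x$, at this node or earlier, it picks a child with probability proportional to the following weights: $\mathbb P_z[h']-\nu(h')$ for a live child, and $\mathbb P_z[h',\ b=z]$ for a terminal child.

We claim that each live $h$ is reached with probability $\nu(h)$ without a submission, and with probability $\mathbb P_z[h]-\nu(h)$ after submitting $x$. This holds at the root. If it holds at $h$, then the weighted rule is applied at $h$ with total probability
$$\mathbb P_z[h]-\mu(h)-\sum_{\text{live children }h'}\nu(h'),$$
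which is exactly the sum of the weights. So each child receives its weight, and the claim passes to the live children.

It also follows that each terminal $h'$ is reached with probability $\mathbb P_z[h',\ b=z]$ after submitting $x$, and with probability $\mathbb P_z[h',\ b\ne z]$ after submitting $-x$. The ideal honest outputs in these two cases are $z$ and $-z$. Hence the simulation is perfect.

Finally, the blocks are independent under $\mathbb P$, and $z$ has conditional mean $S_j$ given the first $j$ of them. Each probability above is thus a product of known factors for the completed blocks and a constant-size sum over the current block. It is a rational number with $O(n)$ bits, so the simulator is efficient. ∎

**Proof of Lemma 10.** Let $D_j=1-|S_j|$, and let $e$ be the sign of $S_{j-1}$, with $e=1$ if $S_{j-1}=0$. Since $|S_j|\ge eS_j$, we have $D_j\le D_{j-1}(1-eW_j/\lambda)$. The sign $eW_j$ is uniform given the past, so
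$$\mathbb E[D_n]\le\mathbb E\big[\sqrt{D_n}\big]\le\gamma^n,\qquad\gamma=\tfrac12\Big(\sqrt{1+1/\lambda}+\sqrt{1-1/\lambda}\Big)<1 .$$
Given the blocks, a party's output and $z$ are independent signs with mean $S_n$. They differ with probability $\mathbb E[1-S_n^2]/2\le\mathbb E[D_n]$. By the symmetry under negation, the same bound holds conditioned on $z=xy$. A union bound over the two parties gives error at most $2\gamma^n$. ∎

**Proof of Corollary 12.** The two alternatives cannot both hold, since XOR would then be computable with full security in the plain model, contrary to Cleve (1986).

Let $M$ be the $0/1$ matrix of $g$. Asharov et al. (2015) prove the following, assuming OT: $g$ is computable with full security if the all-zero vector or the all-one vector is an affine combination of the rows of $M$, or of its columns. Suppose that $g$ is not so computable, so that none of these four conditions holds.

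Since $\mathbf 0$ is not an affine combination of the columns, every vector in the kernel of $M$ has coordinate sum zero. Hence $p^\top M=\mathbf 1^\top$ for some $p$. Symmetrically, $Mq=\mathbf 1$ for some $q$. Since $\mathbf 1^\top$ is not an affine combination of the rows, $\sum_up_u\ne1$.

The vectors $k(u,c)=p_uc-1/|U|$ and $\ell(v,d)=q_vd-1/|V|$ satisfy (1). Using $M_{uv}^2=M_{uv}$,
$$\langle k,\ell\rangle_g=p^\top Mq-1-1+1=\sum_up_u-1\ne0 .$$
So $g$ is correlating, and it is complete by Theorem 11. ∎
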